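\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
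\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Brauer relations and soluble points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve of genus one over a number field need not have a rational point, and one may ask whether it has a point over a soluble extension. We deduce from the finiteness of Tate--Shafarevich groups that it does whenever the field has a real place or the $j$-invariant is not integral. We prove the same for torsors under a large class of abelian varieties of every dimension. Brauer relations in dihedral groups take the place of the Heegner points used by \c Ciperiani and Wiles over $\Q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}
Call a finite extension of a number field $K$ \emph{soluble} if its Galois closure has a soluble group. A \emph{soluble point} on a variety over $K$ is a point over such an extension, that is, one whose coordinates can be written in radicals. It is not known whether every geometrically irreducible curve has one.

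P\'al \cite{Pal} showed that curves of genus $0$, $2$, $3$ and $4$ do. Genus one is harder, because such a curve need not have a map of small degree to the line. \c Ciperiani and Wiles \cite{CW} found soluble points on those genus one curves over $\Q$ that have points everywhere locally and a semistable Jacobian. For related results on the fields that split elements of $\Sha$, see McCallum's account of the work of Kolyvagin \cite{McC}, and Kim \cite{Kim}. All of these arguments use Heegner points. No such points are known for a general elliptic curve over a general number field, or for a general abelian variety over $\Q$.

In this paper the points are supplied instead by Brauer relations, through the following hypothesis on an abelian variety $A/K$:
\begin{equation}
\text{$\Sha(A/L)$ is finite for every soluble extension $L/K$.}\tag{F}
\end{equation}
A proof of the finiteness of Tate--Shafarevich groups over number fields has recently been announced by OpenAI; it is quoted and applied in \cite[\S1]{Geh}. Granting that theorem, all our results are unconditional. We have not examined its proof, and so we keep (F) in the statements.

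Say that a principally polarised $A/K$ of dimension $g$ has \emph{open image} if the image of Galois in $\GSp_{2g}(\Z_p)$ is open for every prime $p$. Its \emph{potential toric rank} at a finite place is the toric rank of its reduction over a local extension where it is semistable.

\begin{thmA}
Let $A$ be a principally polarised abelian variety with open image over a number field $K$, satisfying \textup{(F)}. Suppose that either
\begin{enumerate}
\item $K$ has a real place and $\dim A$ is odd; or
\item $A$ has odd potential toric rank at some finite place of $K$.
\end{enumerate}
Then every torsor under $A$ over $K$ has a soluble point.
\end{thmA}

There is no condition on the period of the torsor or on its local points. In dimension one the hypothesis on the image is not needed.

\begin{corollary}\label{cor:one}
Let $X$ be a curve of genus one over a number field $K$, whose Jacobian $E$ satisfies \textup{(F)}. If $K$ has a real place, or if $j(E)$ is not an algebraic integer, then $X$ has a soluble point.
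\end{corollary}

\subsection{Overview of the proof}
The hypotheses let us assume that $A$ has odd rank over $K$ and over a quadratic extension $F$. Let $L/K$ be a dihedral extension with cyclic decomposition groups, such that $L/F$ is cyclic of degree $p^n$. Three of the primitive relations in the classification of Bartel and Dokchitser \cite{BD}, those of $C_2\times C_2$, $D_{2p}$ and the dihedral $2$-groups, force every character of $\Gal(L/F)$ to occur in $A(L)$ (\S\ref{s:parity}). This step is the method of regulator constants of T.~and V.~Dokchitser \cite{DD1,DD2}; compare also \cite{MR1}.

Descent turns these points into at least $p^n$ classes in $H^1(F,A[p^n])$ whose torsors split over $L$ (\S\ref{s:descent}). We know nothing about the points themselves, but the classes lie in a Selmer group that depends on $L$. We choose $L$ so that this group is generated, up to bounded index, by a class given in advance (\S\ref{s:selmer}, \S\ref{s:cap}). This is possible when the given class is locally cyclic, and every class that we need is a difference of two such classes. The bounded errors are handled with the patched cohomology groups of Sweeting \cite{Sw} (\S\ref{s:patch}), and are finally removed by a soluble base change (\S\ref{s:red}).

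Several of these ideas have precedents. Reaching $\Sha$ through ramified classes is the strategy of \cite{CW}. Splitting a torsor by points on a congruent abelian variety is Mazur's visibility \cite{CM}. Shrinking a Selmer group by auxiliary primes, until the finiteness of $\Sha$ produces a point, is a method of Swinnerton-Dyer \cite{SD}; our way of choosing the primes follows Mazur and Rubin \cite{MR2}.

\subsection{Remarks and applications}
The main step is an analogue for $\Sha$ of the principal ideal theorem.

\begin{thmB}
Let $A/K$ be principally polarised of dimension $g$, satisfying \textup{(F)}. Let $F/K$ be a quadratic extension such that $\rk A(K)$ and $\rk A(F)$ are odd. Let $p$ be a prime and $b\ge2$, and suppose that the image of $G_F$ contains all elements of $\GSp_{2g}(\Z_p)$ that are congruent to $1$ modulo $p^b$.

There is a constant $C$, depending only on $p$, $g$ and $b$, such that the group $p^C\Sha(A/K)[p^\infty]$ is split by a compositum of dihedral extensions of $K$, each cyclic of $p$-power degree over $F$. If $p$ is odd and $G_F$ maps onto $\GSp_{2g}(\Z_p)$, one may take $C=0$.
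\end{thmB}

The open image condition is mild. It follows from $\End A_{\bar K}=\Z$ if $\dim A$ is odd, by Serre \cite{Se2}, or if $A$ has potential toric rank one somewhere, by \cite{Hall} and \cite{LP}. So Theorem A also says something about curves of any genus.

\begin{corollary}\label{cor:curves}
Let $X/K$ be a smooth projective geometrically connected curve whose Jacobian $J$ satisfies \textup{(F)} and has $\End J_{\bar K}=\Z$. Suppose that the genus is odd and $K$ has a real place, or that $J$ has potential toric rank one at some place. Then $X$ has a divisor of degree one over a soluble extension of $K$.
\end{corollary}

Corollary \ref{cor:one} leaves open the case where $K$ is totally imaginary and $j(E)$ is integral. This is a real limit of the method. If $E$ has good reduction everywhere over such a field, then its root number is $+1$ over every quadratic extension of every finite extension of $K$, and the odd ranks that we need do not occur (see \cite{DD3}).

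\subsection{Notation}
We write $G_K$ for the absolute Galois group of $K$, and $G_{K,S}$ for its largest quotient unramified outside $S$. The twist of $A$ by a quadratic character $\eta$ is $A^\eta$. It inherits a principal polarisation and (F) from $A$. The dihedral group of order $2n$ is $D_{2n}=\langle\sigma,s\rangle$, with $\sigma$ a rotation of order $n$; we allow $D_4=C_2\times C_2$. A class in $H^1(K,A)$ is \emph{split} by $L$ if its restriction to $L$ is zero.

\section{Parity of ranks}\label{s:parity}

In this section $A/K$ is principally polarised and satisfies (F).

Let $L/K$ be a soluble Galois extension with group $G$. Let $\Theta=\sum n_HH$ be a Brauer relation in $G$, so that $\sum n_H\Ind_H^G\mathbf 1=0$. The regulator constant of a rational representation $M$ of $G$ is
$$
\cC_\Theta(M)=\prod_H\det\Bigl(\tfrac1{|H|}\langle\,,\rangle\Bigm|M^H\Bigr)^{n_H}\in\Q^\times/\Q^{\times2},
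$$
where $\langle\,,\rangle$ is any non-degenerate invariant pairing. It does not depend on the pairing, and it is multiplicative in direct sums \cite[\S2]{DD2}.

Fix a non-zero invariant exterior form $\omega$ on $A/K$. For a finite place $v$ put
$$
\beta_v=\prod_H\prod_{w|v}\bigl(c_w\,|\omega/\omega^\circ_w|_w\bigr)^{n_H}.
$$
Here $w$ runs over places of $L^H$, and $c_w$ and $\omega_w^\circ$ are the Tamagawa number and a N\'eron form at $w$. The Birch--Swinnerton-Dyer quotients of $A$ over the fields $L^H$ cancel in $\Theta$ \cite[Thm.~2.3]{DD1}. So do the discriminants and the archimedean periods, and the torsion contributes a square. This leaves
\begin{equation}\label{eq:bsd}
\cC_\Theta(A(L)\otimes\Q)\equiv\prod_H|\Sha(A/L^H)|^{n_H}\prod_v\beta_v\pmod{\Q^{\times2}}.
\end{equation}

\begin{lemma}\label{lem:terms}
\leavevmode
\begin{enumerate}
\item If the decomposition group at $v$ is cyclic, then $\beta_v=1$.
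\item If $A$ is semistable at $v$, then $\beta_v=\prod_H\prod_{w|v}c_w^{n_H}$.
\item For $K'/K$ soluble, $|\Sha(A/K')|$ is a square or twice a square. It is a square if $[K':K]$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $\beta_v$ depends only on the restriction of $\Theta$ to the decomposition group, and the only relation in a cyclic group is zero.

(2) A N\'eron form at $v$ remains one after base change, and $\sum n_H[G:H]=0$.

(3) By \cite[Thm.~8]{PS} the order is a square or twice a square. It is a square exactly when the Cassels--Tate pairing $\langle c,c\rangle$ vanishes, where $c\in\Sha[2]$ is the class attached to the polarisation. Over $K'$ this class is the restriction of the one over $K$. Restriction multiplies the local invariants that define the pairing by the local degrees, so $\langle c,c\rangle_{K'}=[K':K]\langle c,c\rangle_K$. (Compare \cite[\S3]{Ces}.)
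\end{proof}

\begin{lemma}\label{lem:biq}
If $G=C_2\times C_2$ and $\Theta=1-\sum_{|H|=2}H+2G$, then
$$\rk A(L)\equiv\sum_v\ord_2\beta_v\pmod 2.$$
\end{lemma}

\begin{proof}
Each of the four characters of $G$ has regulator constant $2$. The orders of $\Sha$ contribute a square to \eqref{eq:bsd}, by Lemma \ref{lem:terms}(3).
\end{proof}

When $L/F$ is cyclic of degree $p^n$, we write $r_k$ for the multiplicity in $A(L)\otimes\mathbb C$ of a character of $\Gal(L/F)$ of order $p^k$.

\begin{proposition}\label{prop:dih}
Let $\Gal(L/K)=D_{2p^n}$, and let $F$ be the fixed field of $\sigma$. If all decomposition groups are cyclic, then $r_k\equiv\rk A(F)\pmod2$ for $1\le k\le n$.
\end{proposition}

\begin{proof}
Let $L_k\subset L$ have degree $p^k$ over $F$. All the $\beta_v$ below equal $1$, by Lemma \ref{lem:terms}(1).

\textbf{Case 1: $p$ is odd.} Consider $L_k/L_{k-1}^{\langle s\rangle}$, with group $D_{2p}$, and the relation $1-2C_2-C_p+2D_{2p}$. The irreducible rational representations are $\mathbf 1$, the sign and $\Q(\zeta_p)$. Each has regulator constant $p$. Taking the $p$-part of \eqref{eq:bsd}, we find that $\rk A(L_{k-1})+p^{k-1}r_k$ is even. Finally, $\rk A(L_{k-1})\equiv\rk A(F)$ modulo $p-1$.

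\textbf{Case 2: $p=2$.} By Lemma \ref{lem:biq}, $\rk A(L_1)=\rk A(F)+r_1$ is even. For $k\ge2$, take in $\Gal(L_k/K)$ the relation
$$\Theta=H-H'+ZH'-ZH,$$
where $H=\langle s\rangle$, $H'=\langle\sigma s\rangle$ and $Z$ is the centre. All four fixed fields have even degree over $K$, so $\cC_\Theta(A(L_k)\otimes\Q)$ is a square.

If $Z$ acts trivially on $M$, then $\cC_\Theta(M)=2^{\dim M^H-\dim M^{H'}}$. For irreducible $M$, the exponent is $\pm1$ for the two linear characters with $\sigma\mapsto-1$, and is $0$ otherwise. The multiplicities of these two characters add up to $r_1$.

The only other irreducible representation is $M=\Q(\zeta)$, with $\zeta$ of order $2^k$, on which $\sigma z=\zeta z$ and $sz=\bar z$. It has multiplicity $r_k$. Here $M^Z=0$ and $M^{H'}=(1+\zeta)M^H$, so the pairing $\mathrm{Tr}(z\bar z')$ gives $\cC_\Theta(M)\equiv N_{\Q(\zeta)/\Q}(1+\zeta)=2$. Hence $r_1+r_k$ is even.
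\end{proof}

\begin{proposition}\label{prop:odd}
Suppose that either
\begin{enumerate}
\item $\dim A$ is odd and $K$ has at least two real places; or
\item $A$ has split semistable reduction of odd toric rank $t$ at a place $v_0$.
\end{enumerate}
Then there are extensions $K'/K$ of degree at most $4$ and $F/K'$ of degree $2$ such that $\rk A(K')$ and $\rk A(F)$ are odd.
\end{proposition}

\begin{proof}
(1) We use a theorem of Morgan \cite[Thm.~1.2 and the remark after it]{Mor}. Let $A$ be principally polarised of odd dimension, over a number field with a real place. Then, for large $X$, exactly half of the characters $\eta$ of order dividing $2$ that ramify only at primes of norm below $X$ give twists $A^\eta$ of odd $2^\infty$-Selmer rank. By (F), this Selmer rank is the rank.

For large $X$, at most a quarter of these characters are non-trivial at every real place of $K$. So some $\eta$ with $\rk A^\eta(K)$ odd is trivial at a real place. Let $K'=K$ if $\rk A(K)$ is odd, and let $K'$ be the field cut out by $\eta$ otherwise. Then $\rk A(K')$ is odd and $K'$ has a real place. By the same theorem, $A/K'$ has a quadratic twist of even rank, and this twist defines $F$.

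(2) Choose a biquadratic extension $K'/K$ with $e=f=2$ at $v_0$, in which the other bad places split. If $c$ is the Tamagawa number at $v_0$, then over an extension with ramification degree $e$ it is $e^tc$. The three quadratic subfields have $e=1,2,2$, so
$$\beta_{v_0}=\frac{2^tc\cdot c^2}{c\cdot2^tc\cdot2^tc}=2^{-t}.$$
The other $\beta_v$ are $1$, and $\rk A(K')$ is odd by Lemma \ref{lem:biq}. In the same way there is a biquadratic $L/K'$ with $\rk A(L)$ odd. The ranks over its three quadratic subfields add up to $\rk A(L)+2\rk A(K')$, so one of them is odd.
\end{proof}

\section{Descent in cyclic extensions}\label{s:descent}

\begin{lemma}\label{lem:descent}
Let $A/F$ be an abelian variety, and let $L/F$ be cut out by a surjection $\psi:G_F\to\Z/p^n\Z$. There is a subgroup $\cK\subset H^1(F,A[p^n])$ of order at least $p^{r_1+\dots+r_n}$ such that every $y\in\cK$ has trivial image in $H^1(L,A)$ and satisfies $2\psi\cup y=0$ in $H^2(F,A[p^n])$.
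\end{lemma}

\begin{proof}
The geometric points of the Weil restriction of $A$ from $L$ to $F$ are the functions $f:\Z/p^n\Z\to A(\bar F)$, with $(hf)(i)=h\bigl(f(i-\psi(h))\bigr)$ for $h\in G_F$. A generator $\sigma$ of $\Gal(L/F)$ acts by $(\sigma f)(i)=f(i+1)$. Let $B$ be the abelian subvariety defined by $\sum_if(i)=0$. Then $\sigma-1$ is an isogeny of $B$, whose kernel is the group $A[p^n]$ of constant functions in $B$. Let $\cK$ be the image of the connecting map
$$B(F)/(\sigma-1)B(F)\hookrightarrow H^1(F,A[p^n]).$$
As $B(F)\otimes\Q=\bigoplus_{k\ge1}\Q(\zeta_{p^k})^{r_k}$, the determinant of $\sigma-1$ on this space is $\pm p^{r_1+\dots+r_n}$. This gives the bound on $|\cK|$. A class $y\in\cK$ vanishes in $H^1(F,B)$, and so in $H^1(L,A)$ by Shapiro's lemma.

The connecting map for $(\sigma-1)^2$ shows that $y$ lifts along
$$\sigma-1:B[(\sigma-1)^2]\to A[p^n].$$
The source consists of the functions $i\mapsto a+ia'$ with $p^na'=0$ and $p^na+\binom{p^n}2a'=0$. Multiplication by $2$ maps it into the module of functions $a+ia'$ with $a,a'\in A[p^n]$. That module is an extension of $A[p^n]$ by itself, with connecting map $\pm\psi\cup(\cdot)$. Since $2y$ lifts to it, $2\psi\cup y=0$.
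\end{proof}

\section{Patched cohomology}\label{s:patch}

\begin{notation}
Until the end of \S\ref{s:cap} we are in the setting of Theorem B. We fix
\begin{center}
\begin{tabular}{l|l}
$\eta$ & the character of $F/K$,\\
$S$ & a finite set of places containing those above $p$ and $\infty$,\\
 & those of bad reduction and those ramified in $F$,\\
$T$, $V$ & $T_pA$ and $T\otimes\Q_p$; also $V^+=V$ and $V^-=V\otimes\eta$,\\
$e$ & the Weil pairing, made $\Z_p$-valued by a generator of $\Z_p(1)$,\\
$T_0\oplus T_1$ & an orthogonal decomposition of $T$ with $T_0$ of rank $2$,\\
$P$ & the plane $T_0\otimes\Q_p$,\\
$u$ & $1+p^b$,\\
$\gamma'$ & $\mathrm{diag}(u,u^{-1},\dots,u,u^{-1})$ in symplectic bases of $T_0$ and $T_1$,\\
$\gamma$ & the identity on $T_0$, and $\gamma'$ on $T_1$.
\end{tabular}
\end{center}
The scalar $u$ and the symplectic maps $\gamma$, $\gamma'$ lie in the image of $G_F$. The representation $V$ is absolutely irreducible for $G_F$, so $V^+\not\cong V^-$.
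\end{notation}

\subsection{Definitions}
The following formalism is that of \cite{Sw}; we recall what we need, with reasons. Fix a non-principal ultrafilter $\cU$ on the positive integers. `Almost all $N$' refers to $\cU$, and $X^*$ is the ultrapower of a group $X$. By taking limits along $\cU$, the group $G_K^*$ acts on every $p$-adic representation of $G_K$.

An \emph{ultraprime} $q$ is a sequence $(q_N)$ of primes of $K$ outside $S$, each with a chosen decomposition group. It has a Frobenius element $\varphi_q\in G_K^*$ and an inertia element $\tau_q\in G_K^*$. We normalise $\tau_q$ to map to the chosen generator of $\Z_p(1)$. We call $q$ \emph{active} if $\varphi_q\in G_F^*$ and $\varphi_q$ acts on $T$ as a positive power of $\gamma$. We call it \emph{silent} if $\varphi_q\in G_F^*$ and $\varphi_q$ acts as $\gamma'$. The letter $Q$ always denotes a finite set of active or silent ultraprimes, whose $N$th terms are distinct and form the set $Q_N$.

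For a finite $G_{K,S}$-module $M$ of $p$-power order and $i\le2$, put
$$
H^i_Q(M)=\prod\nolimits_{\cU}H^i(G_{K,S\cup Q_N},M),\qquad H^i(K_q,M)=\prod\nolimits_{\cU}H^i(K_{q_N},M).
$$
These ultraproducts are finite, because the factors have bounded order. Indeed, restriction to inertia gives
$$|H^1(G_{K,S\cup Q_N},M)|\le|H^1(G_{K,S},M)|\,|M|^{|Q|},$$
and the Euler characteristic formula then bounds $H^2$.

For a $\Z_p$-lattice $Y$ with $G_{K,S}$-action, define the groups of $Y$ and of $Y\otimes\Q_p/\Z_p$ as the inverse and direct limits of those of $Y/p^m$. Define the groups of $W=Y\otimes\Q_p$ by tensoring those of $Y$ with $\Q_p$. Ultraproducts, and inverse limits of finite groups, are exact. So $H^i_Q(Y)/p^n$ injects into $H^i_Q(Y/p^n)$, and there is an exact sequence
\begin{equation}\label{eq:modpn}
0\to H^1_Q(Y)/p^n\to H^1_Q(Y/p^n)\to H^2_Q(Y)[p^n]\to0.
\end{equation}
It follows that the $H^i_Q(Y)$ are finitely generated over $\Z_p$. It also follows that $H^1_Q(Y)\otimes\Q_p/\Z_p$ is the maximal divisible subgroup of $H^1_Q(Y\otimes\Q_p/\Z_p)$, and has finite index. All of this holds equally for the local groups, and for the groups $H^i_Q(F,\cdot)$ defined in the same way over $F$.

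A class in $H^1_Q(Y)$ is represented by a compatible system of sequences of cocycles modulo $p^m$. These define a cocycle $G_K^*\to Y$, which is a coboundary only if the class is zero. If $q\notin Q$, then $H^1_Q$ is the subgroup of $H^1_{Q\cup\{q\}}$ on which $x(\tau_q)=0$.

Now let $W$ be one of $V^\pm$, $\Q_p\otimes\eta$ and $\Q_p(1)\otimes\eta$, and put $W_q=W^{\varphi_q}=W/(\varphi_q-1)W$. As $\varphi_q$ acts trivially on $\Z_p(1)$, the norm of $q_N$ tends to $1$ in $\Z_p$. So in the limit the tame relation says that $\varphi_q$ and $\tau_q$ commute, and the local cohomology is that of the free abelian group on these two elements. Explicitly,
$$
H^1(K_q,W)\cong W_q\oplus W_q,\qquad x\mapsto\bigl(f_q(x),r_q(x)\bigr)=\bigl(x(\varphi_q),x(\tau_q)\bigr),
$$
and $H^2(K_q,W)\cong W_q$. Up to a universal sign, cup products are given by
\begin{equation}\label{eq:cup}
x\cup y=f_q(x)\otimes r_q(y)-r_q(x)\otimes f_q(y).
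\end{equation}
We have $V^\pm_q=P$ if $q$ is active, and $V^\pm_q=0$ if $q$ is silent.

\subsection{Duality and the choice of primes}

\begin{lemma}\label{lem:PT}
The images of $H^1_Q(W)$ and $H^1_Q(W^\vee(1))$ in the sums of the local groups over $S\cup Q$ are exact annihilators of each other.
\end{lemma}

\begin{proof}
For $Y/p^m$ and each $N$ this is Poitou--Tate duality \cite[8.6.10]{NSW}. Passing to the limit, the image of $H^1_Q(Y)$ is the annihilator of $H^1_Q(Y^\vee(1)\otimes\Q_p/\Z_p)$. In the latter group $H^1_Q(Y^\vee(1))\otimes\Q_p/\Z_p$ has finite index. Now invert $p$.
\end{proof}

We will use Sah's argument twice, in the following form. Let $x$ be a cocycle on a group. Suppose that $x$ vanishes on a normal subgroup that acts trivially, and that $z$ is central modulo this subgroup and acts as a scalar $a$. Then $x(zh)=x(hz)$ for all $h$, and therefore
\begin{equation}\label{eq:sah}
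(a-1)x(h)=(h-1)x(z).
\end{equation}
So $(a-1)x$ is a coboundary.

\begin{lemma}\label{lem:cheb}
\leavevmode
\begin{enumerate}
\item Let $U^\pm\subset H^1_Q(V^\pm)$ be subspaces and $\alpha^\pm:U^\pm\to P$ linear maps. There are an active $q\notin Q$ and an integer $k\ge0$ such that $f_q=p^k\alpha^\pm$ on $U^\pm$, for both signs.
\item If $x\in H^1_Q(\Q_p(1)\otimes\eta)$ is non-zero, there is a silent $q\notin Q$ with $f_q(x)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given finitely many cocycles and $h=(h_N)\in G_F^*$, there is a new ultraprime $q$ such that $\varphi_q$ lies in $G_F^*$, acts on $T$ as $h$ does, and gives the cocycles the same values as $h$ does. Indeed, by Chebotarev's theorem we can make the Frobenius of $q_N$ agree with $h_N$ on $F(A[p^N])$ and on the fields cut out by the $N$th terms of the cocycles modulo $p^m$, for all $m\le N$. So it is enough to find a suitable $h$.

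Let $G^0\subset G_F^*$ be the kernel of the action on $T$. Apply \eqref{eq:sah} with an element $z\in G_F$ that acts on $T$ as $u$, and so on $\Q_p(1)$ as $u^2$. It shows that no non-zero class in $H^1_Q(V^\pm)$ or $H^1_Q(\Q_p(1)\otimes\eta)$ vanishes on $G^0$.

(1) Evaluation is a homomorphism
$$G^0\to\Hom(U^+,V^+)\oplus\Hom(U^-,V^-).$$
Its image $I$ is stable under $G_K$. It is a $\Z_p$-module, since we may raise $h_N$ to integer powers that converge in $\Z_p$. The $V^\pm$ are absolutely irreducible and not isomorphic, so $I\otimes\Q_p=\bigoplus_\pm\Hom(U^\pm/U_0^\pm,V^\pm)$ for some subspaces $U_0^\pm$. These are zero by the previous paragraph.

Lift $\gamma$ to $\tilde\gamma\in G_F$, and let $\alpha_0^\pm(x)$ be the $P$-component of $x(\tilde\gamma)$. For some $k$, the pair $p^k(\alpha^\pm-\alpha_0^\pm)$ is the image of an element $h_0\in G^0$. Take $h=h_0\tilde\gamma^{p^k}$.

(2) Lift $\gamma'$ to $\tilde\gamma'\in G_F$, and choose $h_0\in G^0$ with $x(h_0)\neq0$. Then $x$ is non-zero on $\tilde\gamma'$ or on $h_0\tilde\gamma'$.
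\end{proof}

\section{Selmer groups}\label{s:selmer}

In this section all ultraprimes are active. For $v\in S$, let $H^1_f(K_v,V^\pm)$ be the span of the Kummer image of $A(K_v)$, respectively of $A^\eta(K_v)$. It is its own annihilator. Put
$$\cH_Q^\pm=\{x\in H^1_Q(V^\pm):x_v\in H^1_f(K_v,V^\pm)\text{ for all }v\in S\}.$$
By (F), $\dim\cH^+_\emptyset=\rk A(K)$ is odd and $\dim\cH^-_\emptyset=\rk A^\eta(K)$ is even. The maps $V\to V/T=A[p^\infty]\subset A(\bar K)$ give a homomorphism
$$\kappa:\cH_Q^+\to H^1(K,A)^*.$$
We regard $H^1(K,A)$ as a subgroup of its ultrapower.

\subsection{Lifting elements of $\Sha$}

\begin{proposition}\label{prop:lift}
There are a constant $C$ as in Theorem B and a set $Q$ such that $p^C\Sha(A/K)[p^\infty]\subset\kappa(\cH_Q^+)$.
\end{proposition}

\begin{proof}
Write $A_i=T_i\otimes\Q_p/\Z_p$, so that $A[p^\infty]=A_0\oplus A_1$. For any $Q$ and $1\le m\le\infty$, let $R_m\subset H^1_Q(A[p^m])$ consist of the classes $x$ that vanish in $H^1(K_v,A)$ for $v\in S$ and have $x(\tau_q)\in A_0$ for $q\in Q$. Let $R'_m\subset R_m$ be defined by the further conditions $x(\tau_q)=0$ and $x(\varphi_q)\in A_1$.

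\textbf{Step 1.} For finite $m$ these are dual Selmer groups. At $q$, both impose the unramified condition on the $T_1$-component. On the $T_0$-component, $R_m$ imposes nothing and $R'_m$ imposes vanishing. The local condition of $R_m$ at $q$ is thus $p^{2m}$ times larger than that of the usual, self-dual, Selmer group. So the Greenberg--Wiles formula \cite[8.7.9]{NSW} gives $|R_m|=p^{2m|Q|}|R'_m|$.

Now $R_m$ and $R'_m$ are the full preimages of $R_\infty[p^m]$ and $R'_\infty[p^m]$ under the surjection $H^1_Q(A[p^m])\to H^1_Q(A[p^\infty])[p^m]$. Hence
$$|R_\infty[p^m]|=p^{2m|Q|}\,|R'_\infty[p^m]|\qquad\text{for all }m.$$
It follows that $R_\infty\cong R'_\infty\oplus(\Q_p/\Z_p)^{2|Q|}$ as abstract groups.

\textbf{Step 2.} The $\Z_p$-span of the image of $G_F$ contains $p^{C_1}\End T$, for some $C_1$ depending only on $p$, $g$ and $b$. Put $C=C_1+b$. We choose $Q$ so that $p^CR'_\infty=0$.

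Let $y$ be a cocycle $G_K\to A[p^\infty]$, and suppose that $y(h)\in A_1$ for all $h\in G_F$ that act as $\gamma$. Then $y(G_{F(A[p^\infty])})$ is a subgroup of $A_1$ that is stable under $p^{C_1}\End T$. So it is killed by $p^{C_1}$. By \eqref{eq:sah} with $a=u$, the class of $y$ is killed by $p^C$. If $p$ is odd and $G_F$ maps onto $\GSp_{2g}(\Z_p)$, we may take $C_1=0$ and $a=-1$, and so $C=0$.

The Selmer group $\Sel_{p^\infty}(A/K)$ has finitely many elements $y$ of order $p^{C+1}$. For each of them there is, by the above, an active $q$ with $y(\varphi_q)\notin A_1$. Let $Q$ consist of these $q$. Since $R'_\infty\subset\Sel_{p^\infty}(A/K)$, we get $p^CR'_\infty=0$.

\textbf{Step 3.} By the first two steps, $p^CR_\infty$ is divisible. So it is the image of a subspace of $H^1_Q(V)$. For $v\in S$, the largest subspace of $H^1(K_v,V)$ that maps to zero in $H^1(K_v,A)$ is $H^1_f(K_v,V)$. Hence our subspace lies in $\cH_Q^+$. Finally, $R_\infty$ contains $\Sel_{p^\infty}(A/K)$, which maps onto $\Sha(A/K)[p^\infty]$.
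\end{proof}

\subsection{Cyclic classes}

\begin{definition}
A class $x\in\cH_Q^+$ is \emph{cyclic} if $f_q(x)$ and $r_q(x)$ are linearly dependent for every $q\in Q$.
\end{definition}

By \eqref{eq:cup}, the local pairing of $x$ with itself at $q$ is $2e(f_q(x),r_q(x))$. As $P$ is a plane, the condition at $q$ says precisely that this pairing vanishes.

\begin{lemma}\label{lem:cyclic}
Every $x\in\cH_Q^+$ is a difference of two cyclic classes in $\cH^+_{Q\cup\{q'\}}$, for some $q'\notin Q$.
\end{lemma}

\begin{proof}
Define a linear form on $\cH^+_Q$ by $\lambda(z)=\sum_{q\in Q}e(f_q(x),r_q(z))$. By Lemma \ref{lem:cheb}, there are $q'$ and a non-zero $w\in P$ such that $f_{q'}(z)=\lambda(z)w$ for all $z\in\cH_Q^+$. Choose $w'\in P$ with $e(w',w)=-1$.

We claim that there is $y\in\cH^+_{Q\cup\{q'\}}$ with
$$f_q(y)=-f_q(x)\ \text{ and }\ r_q(y)=0\quad(q\in Q),\qquad r_{q'}(y)=w'.$$
By Lemma \ref{lem:PT}, it suffices to check that these local data pair to zero with every $z\in\cH_Q^+$. The pairing is $-\lambda(z)-e(w',f_{q'}(z))=0$, which proves the claim.

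At each $q\in Q$ we have $r_q(y)=0$ and $f_q(x+y)=0$. So both $y$ and $x+y$ have zero self-pairing at all of $S\cup Q$. By reciprocity, the same holds at $q'$. Hence both are cyclic.
\end{proof}

\subsection{Isolating a cyclic class}
For $t=(t_q)\in\Q_p^Q$ put
$$\Sel^\pm(Q,t)=\{y\in\cH_Q^\pm:f_q(y)=t_qr_q(y)\text{ for all }q\in Q\}.$$

\begin{proposition}\label{prop:cut}
Let $x$ be a non-zero cyclic class. There are a non-empty set $Q$ and $t\in\Q_p^Q$ such that $\Sel^+(Q,t)=\Q_px$ and $\Sel^-(Q,t)=0$.
\end{proposition}

\begin{proof}
First consider the effect of adding one ultraprime $q$, with parameter $t_q$, for either sign. Give $H^1(K_q,V^\pm)=P\oplus P$ the quadratic form $e(f,r)$. Let $\Lambda$ be the image in it of the classes that satisfy all the conditions away from $q$. By Lemma \ref{lem:PT}, $\Lambda$ is an isotropic plane. The old and the new Selmer groups are cut out by the isotropic planes
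$$\cL=P\oplus0\qquad\text{and}\qquad\cL'=\{(t_qr,r):r\in P\}.$$
So the dimension changes by $\dim(\Lambda\cap\cL')-\dim(\Lambda\cap\cL)$. Isotropic planes form two families, and two planes are in the same family exactly when they meet in even dimension. Since $\cL\cap\cL'=0$, the change is even. Thus $\dim\Sel^+$ is always odd and $\dim\Sel^-$ is always even.

We can say more in two cases.
\begin{itemize}
\item If $f_q$ maps the old group onto $P$, then $\Lambda=\cL$.
\item If $f_q$ vanishes on the old group, then $\Lambda\cap\cL=0$. So $\Lambda=\{(Mr,r)\}$ for some $M\in\End P$, and we take $t_q$ not to be an eigenvalue of $M$.
\end{itemize}
In both cases $\Lambda\cap\cL'=0$, so the new group is the kernel of $f_q$ on the old one. Only finitely many values of $t_q$ are excluded, so one value serves both signs.

Start with the set of those $q$ for which $r_q(x)\ne0$, and define $t_q$ by $f_q(x)=t_qr_q(x)$. Then $x\in\Sel^+$. By Lemma \ref{lem:cheb}, there is a new $q$ with $f_q(x)=0$ such that, for each sign, $f_q$ maps $\Sel^\pm$ onto $P$ if $\dim\Sel^\pm\ge2$ and vanishes on $\Sel^\pm$ otherwise. Here we use that $\dim\Sel^+\ne2$. Adding $q$ keeps $x$, and lowers by two each dimension that was at least $2$. Do this at least once, and repeat until the dimensions are $1$ and $0$.
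\end{proof}

\section{Capitulation in dihedral extensions}\label{s:cap}

Let $\cS\subset H^1(K,A)$ be the subgroup split by the compositum of all dihedral extensions of $K$ that are cyclic of $p$-power degree over $F$.

\begin{proposition}\label{prop:split}
If $x$ is a cyclic class, then $\kappa(\Q_px)\subset\cS^*$.
\end{proposition}

\begin{proof}
We may assume that $x\ne0$. Take $Q$ and $t$ from Proposition \ref{prop:cut}.

\textbf{Step 1: the extensions.} By Lemma \ref{lem:cheb}(2), we can add finitely many silent ultraprimes to $Q$ so that no non-zero class in $H^1_Q(\Q_p(1)\otimes\eta)$ vanishes at all of them. Call the enlarged set $Q'$. By Lemma \ref{lem:PT}, the map
$$H^1_{Q'}(\Q_p\otimes\eta)\to\bigoplus_{v\in S\cup Q}H^1(K_v,\Q_p\otimes\eta)$$
is onto. So there is a class that vanishes at $S$ and has $(f_q,r_q)=(t_q,1)$ for all $q\in Q$. A non-zero multiple of it comes from a class $\chi\in H^1_{Q'}(\Z_p\otimes\eta)$ that vanishes in $H^1(K_v,\Z_p\otimes\eta)$ for all $v\in S$.

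The restriction of $\chi$ to $G_F^*$ is a homomorphism. It is non-zero because $Q\neq\emptyset$. Let $p^a\Z_p$ be its image, and put $\psi=p^{-a}\chi|_{G_F^*}$.

Fix $n\ge1$, and let $(\chi_N)$ be cocycles that represent $\chi$ modulo $p^{a+n}$. For almost all $N$, the homomorphism
$$(\chi_N,\eta):G_K\to\Z/p^{a+n}\Z\rtimes\{\pm1\}$$
has image $D_{2p^n}$. Let $L_N$ be the field that it cuts out. Then $L_N/F$ is cut out by the $N$th term $\psi_N$ of $\psi$ modulo $p^n$.

The places above $S$ split completely in $L_N/F$. The primes in $Q'_N$ split in $F/K$. All other primes are unramified in $L_N/K$. Hence all decomposition groups are cyclic, and by Proposition \ref{prop:dih} the numbers $r_1,\dots,r_n$ for $L_N/F$ are odd.

\textbf{Step 2: many split classes.} Lemma \ref{lem:descent} now gives subgroups $\cK_N\subset H^1(F,A[p^n])$ of order at least $p^n$. Their elements become Kummer classes over $L_N$. So they are unramified outside $S\cup Q'_N$, and they vanish in $H^1(F_w,A)$ for $w$ above $S$. Therefore $\cK=\prod_{\cU}\cK_N$ is a subgroup of order at least $p^n$ of
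$$
\Sigma_n=\bigl\{y\in H^1_{Q'}(F,T/p^n):\ 2\psi\cup y=0,\ \ y=0\text{ in }H^1(F_w,A)\text{ for all }w\mid S\bigr\}.
$$

\textbf{Step 3: $\Sigma_n$ is nearly cyclic.} Consider the map of finitely generated $\Z_p$-modules
$$
\Phi:H^1_{Q'}(F,T)\to\bigoplus_{w\mid S}T_pH^1(F_w,A)\oplus\bigoplus_{\mathfrak q\mid Q}H^2(F_{\mathfrak q},T),
$$
given by the natural maps at $w$ and by $2\psi\cup(\cdot)$ at $\mathfrak q$. It does not depend on $n$. Since silent ultraprimes have no local cohomology with coefficients in $V^\pm$,
$$H^1_{Q'}(F,V)=H^1_Q(V^+)\oplus H^1_Q(V^-).$$
The non-trivial element of $\Gal(F/K)$ sends $\psi$ to $-\psi$, so $\ker\Phi\otimes\Q_p$ respects this decomposition. By \eqref{eq:cup} and the choice of $\chi$,
$$\ker\Phi\otimes\Q_p=\Sel^+(Q,t)\oplus\Sel^-(Q,t)=\Q_px.$$
After scaling, we may assume that $x\in H^1_Q(T)$ and that its restriction $x_F$ lies in $\ker\Phi$. Let $X_n\subset\Sigma_n$ be the cyclic group generated by $x_F$ modulo $p^n$.

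By \eqref{eq:modpn}, the subgroup $\Sigma_n\cap(H^1_{Q'}(F,T)/p^n)$ has index at most $|H^2_{Q'}(F,T)_{\rm tors}|$ in $\Sigma_n$. It lies in the kernel of $\Phi$ modulo $p^n$, because $T_pH^1(F_w,A)/p^n$ injects into $H^1(F_w,A)$ and $H^2(F_{\mathfrak q},T)/p^n$ injects into $H^2(F_{\mathfrak q},T/p^n)$. In that kernel, the image of $\ker\Phi$ has index at most $|(\coker\Phi)_{\rm tors}|$. Finally, $\Z_px_F$ has finite index in $\ker\Phi$. So
$$[\Sigma_n:X_n]\le p^d,\qquad\text{with $d$ independent of $n$.}$$

\textbf{Step 4.} We now have $|\cK\cap X_n|\ge p^{n-d}$, while $X_n$ is cyclic of order at most $p^n$. Hence $\cK$ contains $p^dx_F$ modulo $p^n$. This means that the $N$th term of $\kappa(p^{d-n}x)$ is split by $L_N$ for almost all $N$, so $\kappa(p^{d-n}x)\in\cS^*$. As $n$ varies, these elements generate $\kappa(\Q_px)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $c\in p^C\Sha(A/K)[p^\infty]$. By Proposition \ref{prop:lift} and Lemma \ref{lem:cyclic}, $c=\kappa(x_1)-\kappa(x_2)$ with $x_1$ and $x_2$ cyclic. By Proposition \ref{prop:split}, the constant sequence $c$ lies in $\cS^*$. So $c\in\cS$.
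\end{proof}

\section{Main reduction}\label{s:red}

We deduce Theorem A by making the torsor locally trivial and divisible by $p^C$. This must be done without changing the image of Galois, on which $C$ depends.

\begin{lemma}\label{lem:tower}
Let $A/K$ be principally polarised, and suppose that the image $\mathcal G$ of $G_K$ in $\GSp_{2g}(\Z_p)$ is open. Enumerate the finite places of $K$ as $v_1,v_2,\dots$. There is a tower of soluble extensions $K=K_0\subset K_1\subset\cdots$ such that, for all $j$,
\begin{enumerate}
\item the real places of $K$ split completely in $K_j$;
\item $G_{K_j}$ has image $\mathcal G$;
\item for $k\le j$, each completion of $K_j$ above $v_k$ contains all extensions of $K_{v_k}$ of degree at most $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a number field and $D/M$ a finite Galois extension. By \cite[Lemma 4.1.2]{CHT}, there is a soluble Galois extension of $M$ that is linearly disjoint from $D$ and has prescribed finite Galois completions at finitely many places. Apply this inductively to $M=K_{j-1}$, with $D$ cut out by the Frattini quotient of $\mathcal G$. This quotient is finite, as $\mathcal G$ has an open finitely generated pro-$p$ subgroup. A closed subgroup that maps onto it is all of $\mathcal G$.
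\end{proof}

\begin{proof}[Proof of Theorem A]
Let $c\in H^1(K,A)$. Towers and composita of soluble extensions are soluble, so we may assume that $c$ has $p$-power order.

The group $\mathcal G$ has finitely many open subgroups of index at most $16$. Choose $b\ge2$ such that all of them contain the congruence subgroup of level $p^b$, and let $C=C(p,g,b)$ be the constant of Theorem B. Take the tower of Lemma \ref{lem:tower}, with union $K_\infty$, and write $i=\sqrt{-1}$.

The field $K_\infty(i)$ is totally imaginary, and its local degrees at all finite places are divisible by $p^\infty$. So it has $p$-cohomological dimension at most one \cite[II.3.3, Prop.~9]{Se1}, and $H^1(K_\infty(i),A)$ is $p$-divisible. Hence, over $K_j(i)$ for large $j$,
$$c=2p^Cc'\qquad\text{with }c'\in H^1(K_j(i),A)[p^\infty].$$
The class $c'$ is non-trivial at only finitely many places, all of them finite. By part (3) of the lemma, we may increase $j$ so that $c'\in\Sha(A/K_j(i))$.

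Let $A^+=A$, and let $A^-$ be the twist of $A$ by $-1$. We identify them over $K_j(i)$. Over that field,
$$2c'=c^++c^-\qquad\text{with }c^\pm\in\Sha(A^\pm/K_j)[p^\infty].$$
Indeed, if $i\notin K_j$ we take for $c^\pm$ the corestrictions of $c'$ for $A^\pm$, and otherwise we take $c^\pm=c'$. Thus $c=p^Cc^++p^Cc^-$.

For large $j$, both $A^\pm/K_j$ satisfy the hypothesis of Proposition \ref{prop:odd}. In case (1) of the theorem, $K_j$ has at least two real places. In case (2), both varieties have split semistable reduction above the given place. So for each sign there are fields $K_j\subset K'\subset F$, with $[F:K']=2$ and $[F:K_j]\le8$, such that $A^\pm$ has odd rank over $K'$ and over $F$.

The group $G_{F(i)}$ acts on $T_pA^\pm$ through a subgroup of index at most $16$ in $\mathcal G$. So Theorem B applies to $A^\pm/K'$ with the constant $C$, and shows that $p^Cc^\pm$ is split by a soluble extension. Hence so is $c$.
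\end{proof}

\section{Applications to curves}

\begin{proof}[Proof of Corollary \ref{cor:one}]
The curve $X$ is a torsor under $E$, and its class comes from $H^1(K,E[n])$ for some $n$. So it is split by an abelian extension of $K(E[n])$. If $E$ has complex multiplication over $\bar K$, then $K(E[n])/K$ is soluble and we are done.

Otherwise $E$ has open image, by Serre's theorem. If $j(E)$ is not integral at a place, then $E$ has potential toric rank one there. So Theorem A applies in both cases of the corollary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
The Jacobian has open image, by the results quoted in the introduction. By Theorem A, the torsor $\Pic^1_X$ has a point over a soluble extension $L$. The obstruction to representing this point by an $L$-rational divisor lies in the Brauer group of $L$, and it vanishes over a cyclic extension of $L$.
\end{proof}

\end{document}
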